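\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=1.2in]{geometry}
\usepackage{amssymb,mathrsfs,mathtools}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\hD}{\widehat{\mathcal D}}
\newcommand{\mM}{\mathscr M}
\newcommand{\mH}{\mathscr H}
\newcommand{\BB}{\mathbb B}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\oo}{\mathfrak o}
\newcommand{\pp}{\mathfrak p}
\newcommand{\mm}{\mathfrak m}
\newcommand{\DR}{\mathbf{DR}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Lo}{\otimes^{\mathbf L}}
\newcommand{\ho}{\mathbin{\widehat\otimes}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spa}{Spa}
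\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}

\title[Direct images of holonomic $\mathscr D$-modules]{Direct images of holonomic $\mathscr D$-modules on rigid analytic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the direct image of a holonomic $\mathscr D$-module along an arbitrary morphism of smooth, quasi-compact, quasi-separated rigid analytic varieties over $\mathbb C(\!(t)\!)$ is constructible. Every affinoid in the target has a finite subanalytic stratification on which the direct image is given by vector bundles with integrable connection, compatibly with base change. We deduce finiteness of de Rham cohomology with holonomic coefficients for Zariski open subsets, tubes and dagger spaces.
\end{abstract}

\maketitle

\section{Introduction}

Finiteness theorems for de Rham cohomology have an absolute form and a stronger relative form. For a morphism $f:X\to Y$ of smooth complex algebraic varieties, the relative form is the theorem of J.~Bernstein that $f_+$ preserves holonomic complexes. It implies that $Y$ can be cut into finitely many smooth pieces over which the de Rham cohomology groups of the fibres form vector bundles with integrable connection \cite[Theorems 3.2.3 and 3.3.1]{HTT}.

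Let $K=k(\!(t)\!)$, where $k$ is a field of characteristic zero. For rigid analytic varieties over $K$ the absolute form is due to F.~R\k{a}czka \cite{R1}, \cite{R2}: a holonomic $\mathscr D$-module on a smooth, quasi-compact, quasi-separated variety has finite dimensional de Rham cohomology. He considers direct images to a point and along closed embeddings, and does not expect a theory like the algebraic one for general morphisms \cite[Remark 4.6]{R2}.

The relative results in rigid geometry that we know of restrict either the morphism or the dimension. A.~Bode's holonomic complexes of D-cap-modules are stable under projective direct images \cite{Bode}, and Bode and F.~Wiersig treat Gauss--Manin connections along Zariski open immersions \cite{BW}. A.-C.~Le Bras and A.~Vezzani prove that $p$-adic relative overconvergent de Rham cohomology is perfect for dualizable motives, such as smooth proper families \cite{LBV}. In \'etale cohomology R.~Huber proves a constructibility theorem for non-proper morphisms to a curve \cite{Huber}. For connections on curves, the variation of the index with the domain is understood through the work of K.~Kedlaya \cite{Ked} and of J.~Poineau and A.~Pulita \cite{PP2}, \cite{PP5}.

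Two examples show what a general theorem has to allow. Let $\BB^n$ be the closed unit polydisc and consider the connection $d+d(xy)$ on $\BB^2$. Its cohomology on the fibre over $y\in\BB^1(K)$ is that of
\[
K\langle x\rangle\xrightarrow{\ \partial_x+y\ }K\langle x\rangle .
\]
This map is bijective if $|y|=1$, and it has the kernel $Ke^{-xy}$ if $|y|<1$. So the Betti numbers jump along an open disc, and Zariski constructibility fails. Next take the trivial connection and Osgood's map $\BB^2\to\BB^3$, $(a,b)\mapsto(a,ab,ae^{tb})$. The Betti numbers of the fibres detect the image, which is not even semianalytic. It is, however, subanalytic in the sense of L.~Lipshitz \cite{Lip}. We show that with subanalytic strata the relative finiteness theorem holds for all morphisms.

Our strata are \emph{charts}. A chart is the locus $g\neq0$ in the generic fibre of $\operatorname{Spf}R$, where $R$ is a quotient of some $k[\![t]\!]\langle\xi_1,\dots,\xi_a\rangle[\![\rho_1,\dots,\rho_b]\!]$ and $g\in tR$. Its \emph{ring} is the noetherian ring $R[1/g]$. A \emph{stratification} is a finite partition into charts obtained by successively imposing conditions $h=0$, $h\ne0$, $|a|\le|h|$ and $|a|<|h|$ (see Subsection \ref{Charts}).

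Let $f:X\to Y$ be a morphism of smooth varieties with $Y$ connected, and let $\mM$ be a $\mathscr D_X$-module. Given a rigid space $S$ over a complete extension of $K$ and a morphism $S\to Y$, let $\mM_S$ be the pullback of $\mM$ to $X\times S$, and put
\begin{equation}\label{GM}
\mH^q_S(f,\mM)=R^{q+2\dim Y}\mathrm{pr}_{S*}\,\DR_{X\times S/S}\bigl(\mathbf R\Gamma_{[X\times_YS]}\mM_S\bigr).
\end{equation}
Here $\mathbf R\Gamma_{[\,\cdot\,]}$ is algebraic local cohomology. For $S=Y$ these are, up to a shift, the cohomology sheaves of $f_+\mM$. For a point $S$ they are the de Rham cohomology groups of $\mM$ along the fibre. If $f$ is smooth and $\mM$ is a vector bundle, they are the usual relative de Rham cohomology sheaves of $X\times_YS\to S$. When $S$ is smooth, the action of its vector fields on $\mM_S$ gives them the Gauss--Manin connection.

\begin{thm}\label{Main}
Let $X$ be a smooth, quasi-compact, quasi-separated rigid analytic variety over $K$ and let $\mM$ be a holonomic $\mathscr D_X$-module. Let $f:X\to Y$ be any morphism to a smooth connected affinoid. Then $Y$ has a stratification into finitely many smooth charts such that, for each stratum $S$ with ring $E$ and each $q$, the following hold.
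\begin{enumerate}
\item The sheaf $\mH^q_S(f,\mM)$ is a vector bundle of constant rank. Together with its Gauss--Manin connection, it comes from a finitely generated projective $E$-module with integrable connection.
\item For every rigid space $T$ over a complete extension of $K$ and every morphism $u:T\to S$, the map $u^*\mH^q_S(f,\mM)\to\mH^q_T(f,\mM)$ is an isomorphism.
\end{enumerate}
In particular, the de Rham Betti numbers of the fibres of $f$, over all complete extensions of $K$, are uniformly bounded, and their level sets are subanalytic.
\end{thm}

No properness, smoothness or flatness of $f$ is assumed, and $\mM$ may be irregular. A quasi-compact target is covered by finitely many such $Y$. When $Y$ is a point we recover R\k{a}czka's theorem. To our knowledge the statement is new already for $\mM=\cO_X$.

Applied to a family of subdomains, the result gives a finiteness statement of Morse type. Let $a_i,b_i\in\cO(X)$ for $1\le i\le m$, where for each $i$ the functions $a_i$ and $b_i$ have no common zero. For $r\in|\ov K^\times|$ set
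\[
X(r)=\{|a_i|\le r|b_i|\text{ for all }i\}\subset X.
\]

\begin{thm}\label{Morse}
Let $X$ and $\mM$ be as in Theorem \ref{Main}. There is a finite set of radii such that the restriction map $H^*_{\dR}(X(r),\mM)\to H^*_{\dR}(X(r'),\mM)$ is bijective whenever $r'\le r$ and $[r',r]$ contains none of them.
\end{thm}

\begin{cor}\label{Open}
De Rham cohomology is finite dimensional in each of the following cases.
\begin{enumerate}
\item The restriction of $\mM$ to a Zariski open subset of $X$, or to the tube of a locally closed subset of the special fibre of a formal model of $X$.
\item A holonomic $\mathscr D$-module on a smooth, quasi-compact, quasi-separated dagger space over $K$.
\item A vector bundle with integrable connection on a smooth chart, defined over the ring of the chart. This includes the bundles in Theorem \ref{Main}.
\end{enumerate}
\end{cor}

In (1) the forms may have essential singularities at the boundary. Part (2) confirms an expectation stated in the introduction of \cite{R2}. Its counterpart for constant coefficients over $p$-adic fields is due to E.~Gro\ss e-Kl\"onne \cite{GK}.

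We now describe the proof. From \cite{R1}, \cite{R2} we take the treatment of a single fibre: embed it in a polydisc, extend scalars to the completed Weyl algebra, choose a lattice and reduce it. In a family there are three obstacles.

The first is that a lattice need not be flat over the base, so that its reduction says little about the fibres. In Section \ref{Flattening} we prove a flattening theorem for modules over completed Weyl algebras. This is where the subanalytic strata arise.

The second obstacle appears for the operator $x\partial_x+y$ on the circle $|x|=1$. It has nonzero cohomology exactly when $y\in\ZZ$, and $\ZZ$ is not subanalytic. So the theorem is false for arbitrary families of holonomic modules, and we must use the action of vector fields on the base. But these need not preserve any lattice, and so they do not act on the reduction. In Section \ref{Exponents} we show by a trace argument that they nevertheless force the roots of the $b$-function of the reduction to be constant.

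The third obstacle is that a holonomic module on the total space need not be finitely generated over the relative differential operators. We remove it in Section \ref{Polydiscs} by another use of flattening, and obtain the theorem for relative polydiscs on strata of maximal dimension. Section \ref{ProofMain} concludes by induction on the dimension of the base, and Section \ref{Applications} contains the applications.

Theorem \ref{Main} describes the direct image on each stratum. We do not describe how the strata are glued, and we do not construct a six-functor formalism. The discreteness of the valuation is used throughout, to make the rings $R$ noetherian. Residue characteristic zero is necessary already when $Y$ is a point.

\section{Preliminary results on charts and relative $\mathscr D$-modules}

We write $\oo=k[\![t]\!]$ and follow \cite[Section 2]{R2} for $\mathscr D$-modules on rigid varieties. Over a ring of differential operators, \emph{holonomic} means finitely generated and of minimal dimension.

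\subsection{Charts and stratifications}\label{Charts}

A \emph{special algebra} is a quotient $R$ of $\oo\langle\xi\rangle[\![\rho]\!]$, for finite sets of variables $\xi$ and $\rho$. We always write $I$ for the radical of $(t,\rho)$ and $\ov R=R/I$. The ring $R$ is noetherian and $I$-adically complete, and $\ov R$ is of finite type over $k$. The $I$-adic completion $R\langle x\rangle$ of $R[x]$ is again special, and so is $R[\![x]\!]$.

A \emph{chart} is a pair $(R,g)$ with $R$ special and $g\in tR$ a nonzerodivisor. Its ring is $E=R[1/g]$. Its space $S=S(R,g)$ is the locus $g\neq0$ in Berthelot's generic fibre of $\operatorname{Spf}R$. We usually denote the chart by $S$, and use $R',I',g',E'$ for a chart $S'$. A reduced affinoid $\Spa A$ is the chart $(A^\circ,t)$.

We use the following facts from \cite[\S7.1]{dJ}. For a complete extension $L/K$, the $L$-points of $S$ are the continuous $\oo$-algebra maps $R\to L^\circ$ that do not kill $g$. The classical points of $S$ correspond to the maximal ideals of $E$, and the completed local rings agree. Moreover, every closed point of $\Spec\ov R$ is the specialization of a classical point of $S$. To find one, take a prime of the corresponding local ring of $R$ that is maximal among those not containing $g$.

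A \emph{subchart} is obtained by finitely many of the following operations on $(R,g)$. After each one we divide by the elements killed by a power of the new $g$.
\begin{enumerate}
\item[(a)] $(R/h,g)$ for $h\in R$. This is the locus $h=0$.
\item[(b)] $(R,gh)$ for $h\in R$. This is the locus $h\neq0$.
\item[(c)] $(R\langle\xi\rangle/(h\xi-a),g)$ for $a,h\in R$ with $h\in E^\times$. This is the locus $|a|\le|h|$.
\item[(d)] $(R[\![\rho]\!]/(h\rho-a),g)$ for $a,h\in R$ with $h\in E^\times$. This is the locus $|a|<|h|$.
\end{enumerate}
On spaces, (a) is a closed immersion and (b)--(d) are open immersions. Operations (c) and (d) correspond to the two division functions of \cite{Lip}, so subcharts of an affinoid are subanalytic. A \emph{stratification} of $S$ is a finite set of subcharts such that, for every $L$, each $L$-point of $S$ lies in exactly one of them. Stratifying the strata gives another stratification.

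We call a chart \emph{smooth of dimension $d$} if $R$ is a domain and there are $y_1,\dots,y_d\in R$ whose differentials form a basis of $\widehat\Omega_{R/\oo}[1/g]$. Here $\widehat\Omega_{R/\oo}$ is the finite $R$-module of continuous differentials. As we are in characteristic zero, $S$ is then smooth of pure dimension $d$ and $E$ is regular. We write $\delta_1,\dots,\delta_d$ for the dual derivations of $E$.

Every chart has a stratification into smooth charts. Indeed, let $\pp$ be a minimal prime of $R$. Choose $h\notin\pp$ in all the other minimal primes such that $(R/\pp,gh)$ is smooth, and apply noetherian induction to $(R/h,g)$.

A smooth subchart $S'$ of a smooth chart $S$ has $\dim S'\le\dim S$. We call it \emph{open} if equality holds. In that case $S'\to S$ induces isomorphisms of completed local rings, and the $y_i$ are coordinates on $S'$ as well.

For base change we also need affinoid algebras. A \emph{test algebra} is either the ring of a chart or an affinoid algebra $E$ over a complete extension of $K$. In the second case we write $E=R[1/g]$ with $g=t$, with $R$ a ring of definition and with $I=tR$. Maps of test algebras are those induced by continuous $\oo$-algebra maps $R\to R'$, for suitable rings of definition. A morphism from an affinoid to a chart gives such a map.

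\subsection{Topologically free modules}

Let $R$ be special. An $R$-module is \emph{topologically free} if it is the $I$-adic completion of a free module. Such a module is flat over $R$, and it embeds in a product of copies of $R$. Linear maps between such modules are continuous, so completed base change $-\ho_RR'$ is a functor on them.

\begin{lem}\label{TopFree}
Let $C^\bullet$ be a complex of topologically free $R$-modules.
\begin{enumerate}
\item If $C^\bullet$ is bounded above and acyclic, then it is contractible.
\item If $C^\bullet$ is bounded and all $H^q(C^\bullet/I)$ are finite free $\ov R$-modules, then $C^\bullet$ is homotopy equivalent to a bounded complex of finite free $R$-modules.
\end{enumerate}
\end{lem}

\begin{proof}
A surjection from a complete module onto a topologically free module splits, as one sees by lifting a topological basis. The same then holds for surjections onto direct summands of topologically free modules. Now (1) follows by descending induction.

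In (2), descending induction gives decompositions $C^q/I=\ov B^q\oplus\ov H^q\oplus\ov T^q$, with $\ov H^q$ finite free and $d:\ov T^q\to\ov B^{q+1}$ bijective. Lift the idempotents to obtain $C^q=B^q\oplus H^q\oplus T^q$. Then $H^q$ is finite free. The map
\[
T^{q-1}\oplus H^q\oplus T^q\to C^q,\qquad(a,b,c)\mapsto da+b+c,
\]
is bijective modulo $I$. Both sides are complete, and projective modulo each $I^l$, so it is bijective. Hence $dT^{\bullet-1}\oplus T^\bullet$ is a contractible, termwise split subcomplex, and the quotient has terms $H^q$.
\end{proof}

\subsection{Relative differential operators}

Fix variables $x=(x_1,\dots,x_n)$. We write $A_n(C)$ for the Weyl algebra over a commutative ring $C$. For a test algebra $E$ put
\[
E\langle x\rangle=R\langle x\rangle[1/g],\qquad\cD_E=E\langle x\rangle[\partial_1,\dots,\partial_n],\qquad
\hD_R=\varprojlim A_n(R/I^l),\qquad\hD_E=\hD_R[1/g].
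\]
For a left $\cD_E$-module $N$ we set $\widehat N=\hD_E\otimes_{\cD_E}N$. We write $\DR(N)$ for its de Rham complex in the variables $x$, placed in degrees $0,\dots,n$.

Suppose that $E$ is the ring of a chart $S$. Then $R\langle x\rangle[\partial]$ is noetherian, and $\hD_R$ is its completion along an ideal generated by central elements. So $\hD_R$ is noetherian and $\cD_E\to\hD_E$ is flat on both sides \cite[\S3.2]{Ber}. Also, $E\langle x\rangle$ is the ring of the chart $\BB^n\times S$. For an open subchart of a smooth chart, comparing completed local rings shows that $E\langle x\rangle\to E'\langle x\rangle$ is flat.

A \emph{lattice} in a $\hD_E$-module is a finitely generated $\hD_R$-submodule $\Lambda$ that is topologically free over $R$ and such that $\Lambda[1/g]$ is the whole module. We write $\ov\Lambda=\Lambda/I\Lambda$. We call a $\cD_E$-module $N$ \emph{universally perfect} if $\DR(N)$ is a perfect complex of $E$-modules and
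\[
E'\Lo_E\DR(N)\to\DR(\cD_{E'}\Lo_{\cD_E}N)
\]
is a quasi-isomorphism for every map of test algebras $E\to E'$.

\begin{lem}\label{Criterion}
Let $E$ be the ring of a chart and let $\Lambda$ be a lattice in a $\hD_E$-module.
\begin{enumerate}
\item For every map of test algebras $E\to E'$ we have $\hD_{R'}\Lo_{\hD_R}\Lambda=\Lambda\ho_RR'$. In particular, lattices are stable under base change.
\item Suppose that $\Lambda[1/g]=\widehat N$ and that $\DR(\ov\Lambda)$ has finite free cohomology over $\ov R$. Then $N$ is universally perfect.
\end{enumerate}
\end{lem}

\begin{proof}
Resolve $\Lambda$ by finite free $\hD_R$-modules. By Lemma \ref{TopFree}(1) the augmented complex is contractible over $R$, so it stays exact after $-\ho_RR'$. This proves (1).

For (2), write operators with the $\partial_i$ on the left. One sees that the Koszul complexes of left multiplication by $\partial_1,\dots,\partial_n$ on $\cD_{E'}$ and on $\hD_{E'}$ resolve the same right module $\omega_{E'}\simeq E'\langle x\rangle$. So over either ring $\DR(-)[n]=\omega_{E'}\Lo-$ (compare \cite[Lemma 3.5]{R2}). Flatness of $\hD_E$ and part (1) now give, naturally in $E'$,
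\[
\DR(\cD_{E'}\Lo_{\cD_E}N)[n]=\omega_{E'}\Lo_{\cD_E}N=\omega_{E'}\Lo_{\hD_R}\Lambda=\bigl(\DR(\Lambda)\ho_RR'\bigr)[1/g'][n].
\]
By Lemma \ref{TopFree}(2), $\DR(\Lambda)$ is homotopy equivalent to a bounded complex $P^\bullet$ of finite free $R$-modules. Thus the right-hand side is $E'\otimes_RP^\bullet[n]$ for all $E'$, including $E'=E$.
\end{proof}

Now let $S$ be a smooth chart. The $\delta_i$ act on $E\langle x\rangle$ and on $\cD_E$ through the coefficients. An \emph{integrable family} over $S$ is a finitely generated $\cD_E[\delta_1,\dots,\delta_d]$-module $N$ such that $N/\mm N$ is a holonomic $\cD_{E/\mm}$-module for every maximal ideal $\mm\subset E$. Its pullback to an open subchart is again an integrable family.

\begin{lem}\label{Localization}
Let $M$ be a holonomic $\cD_K$-module, let $S$ be a smooth chart and let $h\in E\langle x\rangle$. Then $E\langle x\rangle[1/h]\otimes_{K\langle x\rangle}M$ is an integrable family over $S$.
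\end{lem}

\begin{proof}
We use the following theorem of Mebkhout and Narv\'aez Macarro \cite[\S\S3.1--3.2]{MN}. Let $A$ be a regular noetherian $K$-algebra whose maximal ideals all have height $e$ and residue field algebraic over $K$. Suppose that there are $e$ elements of $A$ and $e$ derivations dual to them. Then the localization of a holonomic module over the differential operators of $A$ at any element of $A$ is holonomic.

The ring $E\langle x\rangle$ is of this kind, with $e=n+d$. It is flat over $K\langle x\rangle$. So a good filtration of $M$ induces one of $E\langle x\rangle\otimes M$ with graded module $E\langle x\rangle\otimes\gr M$, on which the symbols of the $\delta_i$ act by zero. Its support has codimension at least $n+d$. Hence $E\langle x\rangle\otimes M$ is holonomic, and its localization at $h$ is finitely generated. The same theorem over $(E/\mm)\langle x\rangle$ shows that the fibres are holonomic.
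\end{proof}

\section{Flattening modules over completed Weyl algebras}\label{Flattening}

In this section we allow finitely many additional central variables $\eta$. Let $W_R$ be the $I$-adic completion of $\hD_R[\eta]$ and let $W_E=W_R[1/g]$. The definition of a lattice and Lemma \ref{Criterion}(1) carry over without change.

\begin{prop}\label{Flat}
Let $S$ be a chart and let $N$ be a finitely generated $W_E$-module. Then $S$ has a stratification into smooth charts $S'$ such that each $W_{E'}\otimes_{W_E}N$ has a lattice.
\end{prop}

The proof is an analytic version of comprehensive Gr\"obner bases \cite{Wei}. For division over a field see \cite{Nar}, \cite{CVV}. The treatment of leading coefficients in Lemma \ref{Leading} follows a device from the theory of subanalytic sets \cite{DvdD}, \cite{Lip}.

\subsection{Monic elements}

The monomials $x^\alpha\partial^\beta\eta^\gamma e_i$ form a topological basis of $W_R^r$. Order them by total degree, then lexicographically in $(\alpha,\beta,\gamma)$, then by $i$. This is a well-ordering. For monomials $m\in W_R$ and $\mu\in W^r_R$, let $m*\mu$ be the monomial obtained by adding exponents. The map $\mu\mapsto m*\mu$ is increasing, and $m\mu-m*\mu$ is an integral combination of monomials of smaller degree.

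Call $P\in W_R^r$ \emph{monic with leading monomial $\mu$} if, modulo $I$, it equals $\mu$ plus a combination of smaller monomials. Then $mP$ is monic with leading monomial $m*\mu$. A monic element stays monic on every subchart.

\begin{lem}\label{Division}
Let $P_1,\dots,P_s$ be monic with leading monomials $\mu_1,\dots,\mu_s$, and let $\Delta$ be the set of all $m*\mu_j$. Let $G\subset W^r_R$ be the closed $R$-span of the monomials outside $\Delta$. Then $W_R^r=G+\sum_jW_RP_j$.
\end{lem}

\begin{proof}
Consider the $R$-linear map $G\oplus W_R^s\to W_R^r$ sending $(P,Q_1,\dots,Q_s)$ to $P+\sum Q_jP_j$. It is surjective modulo $I$, by induction along the well-ordering. Both sides are complete, so it is surjective.
\end{proof}

\begin{lem}\label{Leading}
Let $P=\sum a_\nu\nu\in W_R^r$ and let $\mathfrak a\subset R$ be the ideal generated by the $a_\nu$. Then $S$ has a stratification consisting of the locus $\mathfrak a=0$ and of subcharts $S_\sigma$, indexed by finitely many monomials $\sigma$ with $a_\sigma\ne0$. On $S_\sigma$ the element $a_\sigma$ is invertible and $P/a_\sigma$ is monic with leading monomial $\sigma$.
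\end{lem}

\begin{proof}
By the Artin--Rees lemma there is an $l$ with $\mathfrak a\cap I^{l+j}\subset I^j\mathfrak a$ for all $j$. Since $a_\nu\to0$, we can choose a finite set $\Sigma$ of monomials with nonzero coefficients such that these coefficients generate $\mathfrak a$ and $a_\nu\in I^{l+1}$ for $\nu\notin\Sigma$. For $\nu\notin\Sigma$ we can then write
\begin{equation}\label{Tail}
a_\nu=\sum_{\tau\in\Sigma}c_{\nu\tau}a_\tau,\qquad c_{\nu\tau}\in I,\qquad\lim_\nu c_{\nu\tau}=0.
\end{equation}
For $\sigma\in\Sigma$ define $S_\sigma$ by the conditions
\[
a_\sigma\neq0,\qquad|a_\tau|\le|a_\sigma|\quad(\tau\in\Sigma,\ \tau<\sigma),\qquad|a_\tau|<|a_\sigma|\quad(\tau\in\Sigma,\ \tau>\sigma).
\]
A point where $\mathfrak a$ does not vanish lies in exactly one $S_\sigma$, namely for the largest $\sigma\in\Sigma$ with $|a_\sigma|$ maximal. On $S'=S_\sigma$ we have $a_\tau/a_\sigma\in R'$ for $\tau\in\Sigma$, and $a_\tau/a_\sigma\in I'$ if moreover $\tau>\sigma$. By \eqref{Tail} the remaining quotients $a_\nu/a_\sigma$ lie in $I'$ and tend to zero.
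\end{proof}

\subsection{Proof of Proposition \ref{Flat}}

\begin{proof}
Write $N=W_E^r/J$. For a subchart $S'$ let $J'\subset W^r_{E'}$ be the submodule generated by $J$. We build a tree whose nodes are subcharts $S'$ equipped with a finite list of monic elements of $J'\cap W^r_{R'}$. The root is $S$ with the empty list. At each node define $\Delta$ and $G$ as in Lemma \ref{Division}.

If $J'\cap G=0$, the node is a leaf. In this case Lemma \ref{Division} shows that
\[
G\to W^r_{R'}/(J'\cap W^r_{R'})
\]
is bijective, so its target is a lattice in $W_{E'}\otimes N$.

Otherwise choose $0\neq P\in J'\cap G$, and let the children of the node be the nonempty strata given by Lemma \ref{Leading}. They inherit the list, and on $S'_\sigma$ we add $P/a_\sigma$ to it. Since $\sigma\notin\Delta$, this makes $\Delta$ strictly larger. For the remaining child, $R'$ is replaced by a proper quotient.

By Dickson's lemma, $\Delta$ grows only finitely often along a branch. After that only proper quotients of a noetherian ring are taken, so the branch is finite. By K\"onig's lemma the tree is finite, and its leaves form a stratification of $S$. Lattices are stable under base change, so we may refine it to a stratification into smooth charts.
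\end{proof}

\section{Exponents of the reduction of a lattice}\label{Exponents}

Let $\kappa$ be an algebraically closed field of characteristic zero and let $O=\kappa[\![\pi]\!]$. A derivation $\delta$ of $\kappa$ acts on $\hD_O$ through the coefficients, killing $\pi$, the $x_i$ and the $\partial_i$. This section proves the following rigidity statement for the exponents, which are defined in Subsection \ref{Vfil}.

\begin{prop}\label{Rigid}
Let $\Lambda$ be a finitely generated, $\pi$-torsion-free $\hD_O$-module such that $\Lambda/\pi\Lambda$ is holonomic over $A_n(\kappa)$. Suppose that $\Lambda[1/\pi]$ has an additive endomorphism $\nabla$ with
\[
\nabla(Pm)=\delta(P)m+P\nabla(m)\qquad(P\in\hD_O).
\]
Then $\delta(\alpha)=0$ for every exponent $\alpha$ of $\Lambda/\pi\Lambda$.
\end{prop}

If $\nabla$ preserves $\Lambda$, this is the classical constancy of exponents under isomonodromic deformation. We need it without that assumption.

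\subsection{The $V$-filtration}\label{Vfil}

Let $C$ be a commutative noetherian $k$-algebra. Give $x_i$ weight $1$ and $\partial_i$ weight $-1$, and let $V_jA_n(C)$ be the span of the monomials of weight at most $j$. The associated graded ring is $A_n(C)$ again. The Rees ring is a polynomial ring in one variable over $A_n(C)$, so it is noetherian. An exhaustive filtration $V_\bullet H$ of a module $H$ is \emph{good} if its Rees module is finitely generated.

Put $\theta=\sum x_i\partial_i$. A \emph{$b$-function} of a good filtration is a nonzero polynomial $b$ with
\[
b(\theta-j)V_jH\subset V_{j-1}H\qquad\text{for all }j.
\]
If $V_jH=\sum_iV_jA_n(C)\,m_i$, it suffices to have $b(\theta)m_i\in V_{-1}H$ for all $i$. This is because $\theta\mu=\mu(\theta+j)$ for a monomial $\mu$ of weight $j$.

After Fourier transform, $V$ is the Kashiwara--Malgrange filtration along the origin. For holonomic $A_n(\kappa)$-modules $H$ we use the following standard facts (see \cite{Kas}, \cite{Sab} and \cite[Chapters 2 and 5]{SST}).
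\begin{enumerate}
\item[(V1)] Every good filtration has a $b$-function, and $\gr^VH$ is holonomic. The classes in $\kappa/\ZZ$ of the roots of the minimal $b$-function do not depend on the filtration. The elements of these classes are the \emph{exponents} of $H$.
\item[(V2)] Fix a set $\Xi\subset\kappa$ of representatives of $\kappa/\ZZ$. Then $H$ has a unique good filtration admitting a $b$-function with roots in $\Xi$. Homomorphisms preserve these filtrations, and $H\mapsto\gr^VH$ is exact.
\end{enumerate}

The next lemma is the usual truncation argument (see \cite{OT}), carried out over a ring. It matters that $b$ has constant coefficients.

\begin{lem}\label{Truncation}
Let $H$ be an $A_n(C)$-module with a good filtration that has a $b$-function with coefficients in $k$. Then the cohomology of $\DR(H)$ is finitely generated over $C$.
\end{lem}

\begin{proof}
Grade $\DR(\gr^VH)$ by giving $dx_i$ weight $1$, and let $\iota$ be contraction with the Euler vector field. On $q$-forms we have $d\iota+\iota d=\theta+q$. So $b(d\iota+\iota d-w)$ vanishes in weight $w$, and $b(-w)\in k$ kills the cohomology in weight $w$. That cohomology is therefore zero for $w\gg0$.

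A graded free resolution of the Rees module gives a resolution $F_\bullet\to H$ by finite free modules with shifted $V$-filtrations, such that $\gr^VF_\bullet$ resolves $\gr^VH$. Put
\[
\omega=A_n(C)\big/\textstyle\sum\partial_iA_n(C)\simeq C[x],\qquad Q_\bullet=\omega\otimes_{A_n(C)}F_\bullet .
\]
Up to shifts, $Q_\bullet$ computes $\DR(H)$ and $\gr^VQ_\bullet$ computes $\DR(\gr^VH)$. Hence $\gr^V_wQ_\bullet$ is acyclic for $w\gg0$, and $V_wQ_\bullet\to Q_\bullet$ is a quasi-isomorphism for $w\gg0$. Each term of $V_wQ_\bullet$ is a finite sum of spaces of polynomials of bounded degree, so it is finite over $C$.
\end{proof}

\subsection{Proof of Proposition \ref{Rigid}}

\begin{proof}
Choose $c\ge0$ such that $\nabla_0=\pi^c\nabla$ preserves $\Lambda$, and choose $\Xi$ containing $\alpha$. Each $\Lambda_l=\Lambda/\pi^l\Lambda$ is an iterated extension of copies of $\Lambda_1$, so it is holonomic over $A_n(\kappa)$. Give it the filtration of (V2). Multiplication by $\pi$ is a homomorphism, so it preserves this filtration.

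We first show that $\nabla_0$ preserves it too. Make $\Lambda_l\oplus\Lambda_l$ an $A_n(\kappa)$-module by
\[
P\cdot(m_1,m_2)=(Pm_1,\ Pm_2+\pi^c\delta(P)m_1).
\]
With the filtration $V_j\Lambda_l\oplus V_j\Lambda_l$, this module is a filtered extension of $\Lambda_l$ by itself. So the filtration is good, and the square of a $b$-function of $\Lambda_l$ is a $b$-function for it. It is therefore the filtration of (V2). The map $m\mapsto(m,\nabla_0m)$ is $A_n(\kappa)$-linear, hence filtered, which proves the claim.

Let $\vartheta$ be the operator on $\gr^V\Lambda_l$ that equals $\theta-j$ in degree $j$. It is $A_n(O)$-linear and commutes with $\nabla_0$. Let $\Psi_l$ be its generalized eigenspace for $\alpha$. The identity
\[
[\nabla_0,(\vartheta-\alpha)^{e+1}]=-(e+1)\pi^c\delta(\alpha)(\vartheta-\alpha)^e
\]
shows that $\nabla_0$ preserves $\Psi_l$. By (V2) the sequences $0\to\Psi_l\xrightarrow{\pi}\Psi_{l+1}\to\Psi_1\to0$ are exact, and the maps $\Psi_{l+1}\to\Psi_l$ are surjective. Thus $\Psi=\varprojlim\Psi_l$ is $\pi$-adically separated and torsion-free, and $\Psi/\pi\Psi=\Psi_1$ is holonomic and nonzero.

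Let $\mathcal A=\End_{A_n(O)}(\Psi)$. This $O$-algebra is separated and torsion-free. Its reduction $\mathcal A/\pi\mathcal A$ embeds in $\End_{A_n(\kappa)}(\Psi_1)$, which is finite dimensional because $\Psi_1$ is holonomic. So $\mathcal A$ is a free $O$-module of finite rank $r>0$.

The map $D(a)=[\nabla_0,a]$ is a derivation of $\mathcal A$ extending $\pi^c\delta$. Let $L_a$ be left multiplication by $a$ on $\mathcal A$, so that $L_{D(a)}=[D,L_a]$. In a basis of $\mathcal A$ we have $D=\pi^c\delta+\Gamma$ for some matrix $\Gamma$, and $[\Gamma,L_a]$ has trace zero. Therefore
\[
\operatorname{tr}L_{D(a)}=\pi^c\delta(\operatorname{tr}L_a).
\]
Take $a=\vartheta-\alpha$. Then $D(a)=-\pi^c\delta(\alpha)$, and cancelling $\pi^c$ gives $-r\delta(\alpha)=\delta(\operatorname{tr}L_a)$. But $a$ is nilpotent modulo $\pi$, so $\operatorname{tr}L_a\in\pi O$. Hence $r\delta(\alpha)\in\kappa\cap\pi O=0$.
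\end{proof}

\section{Integrable families on relative polydiscs}\label{Polydiscs}

We now combine the two previous sections to prove a generic form of Theorem \ref{Main} for the projection $\BB^n\times S\to S$.

\begin{prop}\label{Generic}
Let $N$ be an integrable family over a smooth chart $S$. Then $S$ has a stratification into smooth charts such that $\cD_{E'}\otimes_{\cD_E}N$ is universally perfect for every open stratum $S'$.
\end{prop}

By \emph{shrinking} $S$ we mean choosing a stratification into smooth charts and replacing $S$ by each open stratum in turn. In proving the proposition we may shrink $S$ finitely many times.

\subsection{Existence of a lattice}

\begin{lem}\label{FiniteGeneration}
After shrinking $S$, the module $\widehat N$ has a lattice.
\end{lem}

\begin{proof}
By Proposition \ref{Flat} it is enough to make $\widehat N$ finitely generated over $\hD_E$. Choose a finitely generated $\cD_E$-submodule $N_0$ that generates $N$ under the $\delta_i$, and put $N_j=\sum_{|\gamma|\le j}\delta^\gamma N_0$. The quotients $G_j=N_j/N_{j-1}$ form a finitely generated graded module $G$ over $\cD_E[\eta_1,\dots,\eta_d]$, where $\eta_i$ acts by $\delta_i$. By flatness these constructions commute with passage to open subcharts. So by Proposition \ref{Flat} we may assume that $W_E\otimes_{\cD_E[\eta]}G$ has a lattice $\Theta$.

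Take a homogeneous finite presentation of $G$ and project onto degree $j$. This shows that $\widehat G_j$ is a direct summand of $\Theta[1/g]$ as a $\hD_E$-module. We draw two conclusions. First, $\widehat G_j$ is flat over $E$. Second, $\widehat G_j$ embeds in a product of copies of the noetherian domain $E$, so that
\begin{equation}\label{Krull}
\textstyle\bigcap_l\mm^l\widehat G_j=0
\end{equation}
for every maximal ideal $\mm\subset E$.

Fix such an $\mm$. Since $\hD_E$ is flat over $\cD_E$, the $\widehat N_j$ form an exhaustive filtration of $\widehat N$ with quotients $\widehat G_j$. These quotients are $E$-flat, so the $\widehat N_j/\mm$ form an exhaustive filtration of $\widehat N/\mm$ with quotients $\widehat G_j/\mm$. But $\widehat N/\mm=\hD_{E/\mm}\otimes N/\mm$ is a noetherian module, because $N/\mm$ is holonomic. Hence $\widehat G_j=\mm\widehat G_j$ for all large $j$. By \eqref{Krull} these $\widehat G_j$ vanish, and $\widehat N=\widehat N_j$ for some $j$.
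\end{proof}

\subsection{De Rham cohomology of the reduction}

\begin{lem}\label{Reduction}
Let $\Lambda$ be a lattice in $\widehat N$ and let $\pp$ be a prime ideal of $\ov R$. There is an $h\in\ov R\setminus\pp$ such that, for $C=(\ov R/\pp)[1/h]$, the complex $\DR(C\otimes_{\ov R}\ov\Lambda)$ has finite free cohomology over $C$.
\end{lem}

\begin{proof}
Let $F$ be the fraction field of $\ov R/\pp$.

\emph{Step 1: the module $F\otimes\ov\Lambda$ is holonomic.} A closed point of $\Spec\ov R$ is the specialization of a classical point $E\to K'=E/\mm$. By Lemma \ref{Criterion}(1), $\Lambda\ho K'^\circ$ is a lattice in $\hD_{K'}\otimes N/\mm$. The latter module is of minimal dimension \cite[Lemma 3.5]{R2}, so each of its lattices has holonomic reduction \cite[Theorem 1.2]{R1}. Thus $\ov\Lambda$ is holonomic at all closed points.

Now apply generic freeness to the graded module of a Bernstein filtration of $\ov\Lambda/\pp$. It shows that the Hilbert polynomial of the fibres is constant on a dense open subset of $\Spec\ov R/\pp$. This subset contains a closed point, so the generic fibre is holonomic.

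\emph{Step 2: its exponents are algebraic over $k$.} Regard $\pp$ as a prime of the noetherian domain $R$, and choose a discrete valuation ring of $\operatorname{Frac}R$ dominating $R_\pp$. Complete it, choose a coefficient field containing $k$, and extend that field to an algebraic closure $\kappa$. We obtain an injective continuous map $\varphi:R\to O=\kappa[\![\pi]\!]$ with $\varphi^{-1}(\pi O)=\pp$. Units of $O$ have roots of all orders, so we can choose $\pi$ with $\varphi(t)=\pi^e$. Put $L=O[1/\pi]$. Then $\Lambda\ho O$ is a lattice in $\hD_L\otimes_{\cD_E}N$, with reduction $\kappa\otimes\ov\Lambda$.

Let $\delta$ be any $k$-linear derivation of $\kappa$. Its extension to $O$ kills $\oo$, so $\delta\circ\varphi$ is a continuous $\oo$-linear derivation of $R$. Hence
\[
\delta\circ\varphi=\sum_ic_i\,\varphi\circ\delta_i,\qquad c_i=\delta(\varphi(y_i)),
\]
on $E$, and then coefficientwise on $\cD_E$. It follows that the formula
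\[
\nabla(P\otimes m)=\delta(P)\otimes m+\sum_ic_iP\otimes\delta_im
\]
gives a well-defined operator on $\hD_L\otimes_{\cD_E}N$. By Proposition \ref{Rigid}, $\delta$ kills the exponents of $\kappa\otimes\ov\Lambda$. This holds for all $\delta$, so the exponents are algebraic over $k$.

\emph{Step 3: conclusion.} Choose finitely many generators $m_i$ of $\ov\Lambda$, and give each base change of $\ov\Lambda$ the filtration $V_j=\sum V_jA_n\,m_i$. By (V1) and Step 2 there is a nonzero polynomial $b$ over $k$ with $b(\theta)m_i\in V_{-1}(\kappa\otimes\ov\Lambda)$ for all $i$. These finitely many relations descend to $F$, and they hold over $C$ for a suitable $h$. By Lemma \ref{Truncation} the cohomology of $\DR(C\otimes\ov\Lambda)$ is finitely generated. It becomes free after inverting one more element.
\end{proof}

\subsection{Proof of Proposition \ref{Generic}}

\begin{proof}
By Lemma \ref{FiniteGeneration} we may assume that $\widehat N$ has a lattice $\Lambda$. By Lemma \ref{Reduction} and noetherian induction, $\Spec\ov R$ is a finite disjoint union of locally closed subsets $\Spec C$, with $C=(\ov R/\pp)[1/h]$, over which $\DR(C\otimes\ov\Lambda)$ has finite free cohomology. These are bounded complexes of free modules, so the property survives every further base change.

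Lift $h$ and generators $a_1,\dots,a_s$ of $\pp$ to $R$. The tube of $\Spec C$ is the subchart
\[
h\neq0,\qquad1\le|h|,\qquad|a_1|<1,\ \dots,\ |a_s|<1 .
\]
These tubes stratify $S$. Refine them into smooth charts $S'$. For each $S'$ the map $\ov R\to\ov{R'}$ factors through some $C$, so Lemma \ref{Criterion}(2) applies to the lattice $\Lambda\ho R'$.
\end{proof}

\section{Proof of the Main Theorem \ref{Main}}\label{ProofMain}

We prove a slightly more general statement. Let $Z\subset X\times Y$ be the common zero locus of functions $h_1,\dots,h_r\in\cO(X\times Y)$. For $S\to Y$ let $Z_S\subset X\times S$ be its preimage. Then $\mathbf R\Gamma_{[Z_S]}\mM_S$ is represented by the complex
\begin{equation}\label{Cech}
\mM_S\to\bigoplus_j\mM_S[1/h_j]\to\dots\to\mM_S[1/h_1\cdots h_r].
\end{equation}

\begin{thm}\label{Supports}
Let $X$, $Y$ and $\mM$ be as in Theorem \ref{Main}. Its conclusions hold for the sheaves
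\[
\mH^q_S(Z,\mM)=R^q\mathrm{pr}_{S*}\,\DR_{X\times S/S}\bigl(\mathbf R\Gamma_{[Z_S]}\mM_S\bigr).
\]
\end{thm}

Theorem \ref{Main} is the case where $Z$ is the graph of $f$. The graph is cut out by the functions $f^*a\otimes1-1\otimes a$, where $a$ runs through finitely many topological generators of $\cO(Y)$.

\begin{proof}
In this proof all test algebras are algebras over $\cO(Y)$.

\emph{Step 1: a functorial complex.} Choose a finite cover $\mathcal U$ of $X$ by affinoids that have coordinate systems and on which $\mM$ is globally finitely presented. We require that the intersection of any two members is a union of members. To arrange this, start from a finite cover $\{U_i\}$ by such affinoids, and treat the sets $P$ of indices in order of increasing size. Cover the separated space $\bigcap_{i\in P}U_i$ by a finite family of affinoids, stable under intersection, such that its intersection with each affinoid chosen earlier is a union of members of the family.

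For $U=\Spa B\in\mathcal U$ and a test algebra $E$, put $B_E=(B^\circ\ho_\oo R)[1/g]$. If $h$ is a product of some of the $h_j$, we have the $E$-linear de Rham complex
\[
C_{U,h}(E)=B_E[1/h]\otimes_B\mM(U)\otimes_B\Omega^\bullet(U).
\]
Form the total complex over $h$ as in \eqref{Cech}. Then form the total complex over all chains $U_0\supsetneq\dots\supsetneq U_p$ in $\mathcal U$, where such a chain contributes the complex for $U_p$ in degree $p$. The result $C(E)$ is functorial in $E$. It has a finite functorial filtration whose quotients are shifts of the complexes $C_{U,h}(E)$.

If $T=\Spa E$ is affinoid, then
\begin{equation}\label{Compute}
C(E)\simeq\mathbf R\Gamma\bigl(X\times T,\DR_{X\times T/T}(\mathbf R\Gamma_{[Z_T]}\mM_T)\bigr).
\end{equation}
Indeed, on $U\times T$ the sheaves involved are filtered colimits of coherent sheaves, so they are acyclic and have the stated sections. The members of $\mathcal U$ containing a given point form a poset with a least element. Its nerve is contractible, so the complex of chains computes cohomology.

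\emph{Step 2: passage to polydiscs.} Fix $U$ and $h$. Choose a closed embedding $i:U\to\BB^n$, of codimension $c$, and lift $h$ to $\cO(Y)\langle x\rangle$. By \cite[Lemmas 2.7 and 4.2]{R2}, $i_+(\mM|_U)$ corresponds to a holonomic $\cD_K$-module $M$. Set
\[
N_E=E\langle x\rangle[1/h]\otimes_{K\langle x\rangle}M.
\]
The natural map from the de Rham complex of $\mM(U)$ to $\DR(M)[c]$ constructed in \cite[Lemma 4.2(4)]{R2} is $K\langle x\rangle$-linear in each degree. By extension of scalars it gives a map
\begin{equation}\label{Embed}
C_{U,h}(E)\to\DR(N_E)[c],
\end{equation}
functorial in $E$. This is a quasi-isomorphism by the same computation. Namely, Zariski locally on $\Spec K\langle x\rangle$ there are coordinates adapted to $U$. In them, $N_E$ is the module of polynomials in the $c$ normal derivations over $B_E[1/h]\otimes_B\mM(U)$. The Koszul complex of these derivations has cohomology $B_E[1/h]\otimes_B\mM(U)$, concentrated in degree $c$.

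The map $K\langle x\rangle\to E\langle x\rangle$ is flat for every test algebra, since projections from products and extensions of the ground field are flat. Hence
\begin{equation}\label{TorIndependence}
\cD_{E'}\Lo_{\cD_E}N_E=N_{E'}
\end{equation}
for all maps $E\to E'$. In particular, if $N_E$ is universally perfect over a chart, then so is $N_{E'}$ over every subchart.

\emph{Step 3: induction on the dimension.} We claim that every smooth subchart $S$ of $Y$ has a stratification into smooth charts $S'$ with all $N_{E'}$ universally perfect. By Lemma \ref{Localization}, $N_E$ is an integrable family over $S$. Proposition \ref{Generic} gives a stratification whose open strata have the required property. The other strata are smooth charts of smaller dimension, and the claim follows by induction on $\dim S$.

Apply the claim successively to the finitely many pairs $(U,h)$. We get a stratification of $Y$ into smooth charts over which all the corresponding modules are universally perfect. Let $S$ be a stratum. By \eqref{Embed} and \eqref{TorIndependence}, the complex $C(E)$ is perfect and $E'\Lo_EC(E)\simeq C(E')$ for every map of test algebras $E\to E'$.

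\emph{Step 4: conclusion.} The commuting derivations $\delta_i$ act on each $B_E$ through the second factor, and hence on $C(E)$. So $H^q=H^q(C(E))$ is a finitely generated $E$-module with integrable connection. Such a module is free over each completed local ring of $E$, by the argument of \cite[Proposition 8.8]{Katz}, so it is projective. Its rank is constant because $E$ is a domain. It follows that
\[
H^q(C(E'))=E'\otimes_EH^q
\]
for all $E\to E'$. Apply this and \eqref{Compute} to the affinoid open subsets of any $T\to S$. We get $\mH^q_T(Z,\mM)=\cO_T\otimes_EH^q$, compatibly with pullback. For $T=S$ the connection induced by the $\delta_i$ is by definition the Gauss--Manin connection. This proves (1) and (2). The statement on Betti numbers is the case where $T$ is a point.
\end{proof}

\section{Proof of Theorem \ref{Morse} and Corollary \ref{Open}}\label{Applications}

\subsection{Critical radii}

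\begin{lem}\label{Annuli}
For every stratification of $\BB^1$ there are radii $0=r_0<r_1<\dots<r_l=1$ in $|\ov K|$ such that each annulus $r_{j-1}<|s|<r_j$ is contained in one stratum.
\end{lem}

\begin{proof}
It suffices to find, for a given subchart, radii such that each of the annuli either lies in the subchart or misses it. We argue by induction on the number of operations (a)--(d).

Suppose that an annulus $r'<|s|<r$ lies in $S(R,g)$. An element of $R$ restricts to a bounded Laurent series $\sum c_js^j$ over $K$ on it. The nonzero numbers $|c_j|r^j$ are bounded and lie in a discrete subgroup of $\mathbb R_{>0}$, so they attain their maximum. The same is true at $r'$ if $r'>0$, and if $r'=0$ there are no terms with $j<0$. Hence a nonzero such series has only finitely many slopes on the annulus.

After removing finitely many circles, any given element of $R$ is therefore either zero or a unit of absolute value $|c||s|^e$, with $c\in K^\times$, on each remaining annulus. After removing finitely many more, a condition (a)--(d) holds everywhere or nowhere on each annulus.
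\end{proof}

\begin{proof}[Proof of Theorem \ref{Morse}]
We include $1$ among the radii and first treat $r<1$. Pull $\mM$ back to $X\times\BB^m$, with coordinates $w_i$ on the second factor. Let $Y=\BB^1$ have coordinate $s$, and let $Z$ be given by $a_i=sb_iw_i$ for all $i$.

Let $T\to Y$ be a morphism with $s$ invertible on $T$. Then $Z_T$ is the graph of the functions $a_i/sb_i$ on the open subset
\[
\mathcal X_T=\{|a_i|\le|sb_i|\text{ for all }i\}\subset X\times T.
\]
Local cohomology along this graph is the $\mathscr D$-module direct image from the graph, placed in degree $m$. So, as in \eqref{Embed}, $\mH^{q+2m}_T(Z,\mM)$ is the $q$-th relative de Rham cohomology sheaf of $\mM$ on $\mathcal X_T\to T$. Take the stratification of Theorem \ref{Supports} and the radii of Lemma \ref{Annuli}.

Suppose that $[r',r]$ contains none of these radii, and consider the smooth connected affinoid
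\[
T=\{(s,s'):r'\le|s'|\le|s|\le r\}.
\]
Its two projections to $Y$ factor through a single stratum. They give open subsets $\mathcal X'_T\subset\mathcal X_T$ of $X\times T$, whose relative de Rham cohomology sheaves are vector bundles compatible with base change. Restriction from $\mathcal X_T$ to $\mathcal X'_T$ commutes with $\partial_s$ and $\partial_{s'}$, so the induced map of vector bundles has constant rank. It is the identity at a point with $s=s'$, hence an isomorphism. Evaluating at a classical point with $|s|=r$ and $|s'|=r'$ proves the assertion over a finite extension of $K$, and so over $K$.

For $r'>1$ the same argument applies to the equations $sa_i=b_iw_i$, which give the subsets $X(1/|s|)$.
\end{proof}

\subsection{Proof of Corollary \ref{Open}}

\begin{proof}
Suppose that a space is an increasing admissible union of a sequence of open subsets whose Betti numbers are bounded by a constant. Then $\varprojlim^1$ of their cohomology groups vanishes. So the cohomology of the union is the inverse limit, and it satisfies the same bound.

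(1) By Theorem \ref{Morse}, this observation applies to the sets $\{b\neq0\}=\bigcup_r\{1\le r|b|\}$ and $\{\max|a_i|<1\}$ in any quasi-compact open subset of $X$. A Zariski open subset has a finite admissible cover by sets of the first kind, and a tube has one by sets of the second kind. Each kind is stable under intersection, so the \v{C}ech spectral sequence gives the claim.

(2) By the \v{C}ech spectral sequence we may assume that the space is affinoid and has coordinates, and that the sheaf comes from a holonomic module. The dagger algebra is then $\varinjlim_{r\to1^+}\cO(X(r))$, where $X$ is a smooth affinoid with coordinates and $X(r)=\{\max|a_i|\le r\}$. After shrinking $X$, the module comes from a finitely presented $\mathscr D(X)$-module $M$. The modules $\operatorname{Ext}^j(M,\mathscr D(X))$ with $j<\dim X$ are finitely generated and vanish in the colimit. So they vanish on $X(r)$ for $r$ close to $1$, and we may assume that $M$ is holonomic. The overconvergent cohomology is $\varinjlim H^*_{\dR}(X(r),M)$, and by Theorem \ref{Morse} this system is eventually constant.

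(3) Let $H$ be a finitely generated module with integrable connection over the ring of a smooth chart $S(R,g)$, where $R=\oo\langle\xi\rangle[\![\rho]\!]/J$. Let $T$ be the chart $(\oo[\![s,s']\!],tss')$ and consider
\[
\mathcal X=\{|\rho_j|\le|s|\text{ for all }j,\ |s'|\le|g|\}\subset S\times T.
\]
This space is smooth over $T$, and its fibres are affinoids that exhaust $S$. The functions $x=(\xi,z,w)=(\xi,\rho/s,s'/g)$ embed it as a closed subspace of $\BB^n\times T$. Its equations are $\phi(\xi,sz)=0$ for $\phi\in J$ and $wg(\xi,sz)=s'$, and they lie in $\oo[\![s,s']\!]\langle x\rangle$.

Let $T'$ be a smooth subchart of $T$, with ring $E'$. Pull $H$ back to the quotient of $E'\langle x\rangle$ by these equations, and let $N$ be its $\mathscr D$-module direct image to $E'\langle x\rangle$. Filtering by the order in the normal directions shows that $N$ is flat over $E'$. Its fibre at a classical point is the direct image of $H$ from the fibre of $\mathcal X$. So $N$ is an integrable family. By Proposition \ref{Generic} the Betti numbers of $H$ on the fibres of $\mathcal X$ are bounded on the open strata of a stratification of $T'$. By induction on $\dim T'$ they are bounded on all classical points of $T$, and the observation at the start of the proof applies.
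\end{proof}

\end{document}
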